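\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}

\def\zz{{\bf Z}}
\def\qq{{\bf Q}}
\def\rr{{\bf R}}
\def\cc{{\bf C}}
\def\alt{\operatorname{Alt}}
\def\sym{\operatorname{Sym}}
\def\ad{\operatorname{ad}}
\def\rk{\operatorname{rank}}
\def\ind{\operatorname{ind}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Two--Knot Groups that Cannot Occur Smoothly}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Knot group, smoothing, Casson--Gordon invariant, instanton}

\begin{abstract}
Infinitely many groups are the fundamental group of the complement of a locally flat 2--sphere in the 4--sphere, but not of the complement of any smooth one. Hence any characterization of 2--knot groups must depend on the category. The groups are HNN extensions of finite groups. Each is the fundamental group of a topological homology $S^1\times S^3$, and none is the fundamental group of a closed orientable smooth 4--manifold of Euler characteristic 0.
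\end{abstract}

\maketitle

\section{Introduction}

A topological 2--knot is a locally flat 2--sphere in $S^4$, and its group is the fundamental group of its complement. Let $p=61$, let $u$ be a positive integer, and set $N=28pu$. Let $D$ be the perfect double cover of the alternating group $\alt_N$. Let $g_1$ be a product of $28u$ disjoint $p$--cycles and $g_2$ the product of $27u$ of them, both lifted to elements of order $p$ in $D$. Define
$$B=\zz_p\times D,\qquad c_1=(1,g_1),\qquad c_2=(-1,g_2),$$
$$G_u=\langle B,t\ |\ tc_1t^{-1}=c_2\rangle .$$
These groups are distinguished by the orders of their largest finite subgroups. We prove two theorems about them.

\begin{theorem}\label{top}
If $u=n!$ and $n$ is sufficiently large, then $G_u$ is the group of a topological 2--knot.
\end{theorem}

\begin{theorem}\label{smooth}
No $G_u$ is the fundamental group of a closed orientable smooth 4--manifold of Euler characteristic 0. In particular, $G_u$ is not the group of a smooth 2--knot in $S^4$, or in any smooth homology 4--sphere.
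\end{theorem}

The second statement of Theorem~\ref{smooth} follows from the first by surgery on the knot.

Kervaire characterized the groups of knots in $S^n$, and the fundamental groups of homology $n$--spheres, for $n\ge5$ \cite{ke1,ke2}. In both problems the smooth and topological answers agree. Hausmann and Weinberger \cite{hw} showed that neither characterization holds in dimension four. Their obstructions, like those collected in \cite{hi}, apply equally in the two categories. Livingston \cite{li} asked whether the answer for homology 4--spheres depends on the category. The theorems above settle the corresponding question for knots. The question for homology spheres is not settled here; see Section~\ref{open}.

Miller Eismeier \cite{me} recently proved that the least Euler characteristic of a closed oriented 4--manifold with a given group can depend on the category. Our examples show that this happens among knot groups. Conway and Galvin \cite{cga} found nonsmoothable nonorientable surfaces in $S^4$; the group of each is $\zz_2$, which also occurs smoothly. Taniguchi \cite{tan} proved that certain Seifert hypersurfaces of a smooth 2--knot force its group to have irreducible $SU(2)$ representations, and that this fails topologically.

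The proofs compare two estimates for the Casson--Gordon signatures of a 2--knot. These were introduced by Ruberman \cite{ru1}, who also constructed topological knots on which they take unusual values \cite{ru2}. The group $G_u$ forces the signatures to lie close together, while a smooth structure forces two of them apart. The numbers 61, 28 and 27 are chosen so that the estimates conflict and a topological example still exists.

Several ideas come from earlier work. A smooth 2--knot whose group is a proper HNN extension of a finite group appears in \cite{bh}. The construction proceeds by cancelling hyperbolic forms, as in \cite{hk}. The obstruction uses Taubes's gauge theory on periodic manifolds \cite{ta}, together with Furuta's idea of letting a finite group act on the moduli space of charge one \cite{fu}.

\vskip.1in
\noindent{\bf Notation and Conventions} Manifolds are oriented. We write $G=G_u$ and $\zeta=e^{2\pi i/p}$. The character $1\mapsto\zeta^a$ of $\zz_p$ is denoted $\cc_a$, as is any local system induced from it. Signatures are denoted $\sigma$.

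\section{Signatures}\label{sig}

\subsection{Casson--Gordon Invariants}

Let $Y$ be a closed 3--manifold with a homomorphism $\pi_1(Y)\to\zz_p$. Then $p$ copies of $Y$ bound a connected 4--manifold $P$ over $\zz_p$, and we set
$$s(a)=\sigma(P;\cc_a)-\sigma(P).$$
This is $p$ times the invariant of \cite{cg}. It satisfies $s(0)=0$ and $s(-a)=s(a)$. Let $\bar s$ be its average over $\zz_p$, and extend $s$ additively to all representations of $\zz_p$. If $\xi$ is a unitary local system on a compact smooth 4--manifold $W$, factoring through $\zz_p$ on each boundary component $Y$, then by \cite{aps}
\begin{equation}\label{aps}
p\,\big(\sigma(W;\xi)-\rk(\xi)\,\sigma(W)\big)=\sum_Y s(\xi|_Y).
\end{equation}

\subsection{A Homology Lens Space with Small Signatures}

\begin{theorem}\label{lens}
There is a closed 3--manifold $Y$ with a surjection $\pi_1(Y)\to\zz_p$ such that the $p$--fold cover is a homology sphere, $\bar s=60$, and $|s(a)-\bar s|\le55$ for all $a\ne0$.
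\end{theorem}

\begin{proof}
For $a\neq0$ define $y(a)$ by $y(a)\equiv p-2a^2 \pmod{2p}$ and $0<y(a)<2p$. Modulo 61, the numbers $-1$, $3=8^2$ and $5=26^2$ are squares and 2 is not. Thus $y(1),\dots,y(30)$ are the odd nonresidues between 0 and 122, a set symmetric about 61. It follows that $7\le y(a)\le115$ and $\sum_{a=1}^{30}y(a)=30p$. It suffices to arrange that $s(a)=y(a)$.

Suitably oriented, $p$--surgery on a knot $J\subset S^3$ has
$$s(a)=s_0(a)+p\,\sigma_J(\zeta^a),\qquad s_0(a)=2a(p-a)-p,$$
for $0<a<p$, where $\sigma_J$ is the Tristram--Levine signature \cite{cg}. The numbers $\epsilon(a)=(y(a)-s_0(a))/p$ are even integers, and their sum for $1\le a\le30$ is $30-590=-560$. Hence an even number of these thirty are $2$ modulo $4$.

The class number of $\qq(\zeta)$ is $76301$, which is odd \cite{was}. Since $\qq(\zeta)$ is ramified over its real subfield at the prime $\mathfrak p=(2-\zeta-\zeta^{-1})$, that subfield has odd narrow class number. So it has units with every pattern of signs. Choose a unit $v$ that is negative under $\zeta\mapsto\zeta^a$ exactly when $\epsilon(a)\equiv2\pmod4$. Its norm is 1 and is congruent to $v^{30}$ modulo $\mathfrak p$, so $v$ is a square modulo $\mathfrak p$. The real units $(\zeta^j-\zeta^{-j})/(\zeta-\zeta^{-1})$ represent all nonzero residues. After multiplying by the square of one of them, $v\equiv1$ modulo $\mathfrak p$.

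Now $v=\Delta(\zeta)$ for a symmetric integral Laurent polynomial with $\Delta(1)=1$. Let $J$ be a knot with Alexander polynomial $\Delta$. Since $v$ is a unit, the $p$--fold cover of $p$--surgery on $J$ is a homology sphere. The sign of $\Delta(\zeta^a)$ is $(-1)^{\sigma_J(\zeta^a)/2}$, so $\sigma_J(\zeta^a)\equiv\epsilon(a)\pmod4$.

Finally, for each $a$ the character $4(\cc_a+\cc_{-a})$ is the multisignature of a nonsingular even form over $\zz[\zz_p]$ \cite[Theorem 13A.4]{wa}. Any such form is realized by attaching 2--handles to $Y\times I$ along a null homotopic link. This preserves the homology of the $p$--fold cover of the boundary, and by (\ref{aps}) it changes $s(\pm a)$ by $4p$ and no other value. Using these forms and their negatives gives $s=y$.
\end{proof}

\section{Representations of the Base Group}\label{reps}

Subgroups of odd order in $\alt_N$ are identified with their unique lifts to $D$. We use twice the elementary fact that two cycles with exactly one common point generate a group containing the alternating group on the union of their supports.

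\subsection{Complex Representations}

\begin{lemma}\label{ratio}
In a complex representation $V_0$ of $D$, the eigenvalues $\zeta,\dots,\zeta^{p-1}$ of $g_i$ have a common multiplicity $\nu_i$, and $55|\nu_1-\nu_2|\le\nu_1+\nu_2$.
\end{lemma}

\begin{proof}
The cycles of $g_1$ generate a subgroup $(\zz_p)^{28u}$. Its normalizer is transitive on the characters with exactly $j$ nonzero coordinates, so these occur in $V_0$ with equal multiplicity. Choose one at random, and let $j_i$ be the number of its nonzero coordinates that belong to cycles of $g_i$. It takes a given value other than 1 on $g_i$ with probability $e_i/p$, where $e_i$ is the expected value of $1-(-1/60)^{j_i}$.

If $j=0$ then $e_1=e_2=0$. If $j=1$ then $e_1/e_2=28/27$. If $j\ge2$ then $j_i=0$ with probability at most $28^{-2}$, and both $e_i$ lie between $0.99$ and $1.02$. In every case $55|e_1-e_2|\le e_1+e_2$. Sum over $j$.
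\end{proof}

Let $V=\cc_a\otimes V_0$, a representation of $B$. Write $V|c_i$ for the representation of $\zz_p$ in which 1 acts as $c_i$, and $m_i$ for the dimension of its fixed space. As a virtual representation, $V|c_i$ consists of $\nu_i$ regular representations and $\dim V-p\nu_i$ copies of $\cc_{\pm a}$. Hence, for any $Y$,
\begin{equation}\label{diff}
s(V|c_1)-s(V|c_2)=p(\nu_1-\nu_2)(\bar s-s(a)),\qquad
m_i=\begin{cases}\nu_i&a\ne0,\\ \dim V-60\nu_i&a=0.\end{cases}
\end{equation}

\subsection{Modular Representations}

In this subsection $u=n!$ with $n\ge5$, and $V$ is a simple $B$--module, over an algebraically closed field of any characteristic $\ell$, on which $D$ acts nontrivially. The factor $\zz_p$ acts by scalars.

\begin{lemma}\label{free}
The dimension of $V$ is at least $N/5$, and $V|c_i$ has a free summand of rank at least $\dim V/300$.
\end{lemma}

\begin{proof}
Choose $r\in\{3,5\}$ different from $\ell$. Arrange the $p$--cycles of $g_1$ as the rows of $r\times p$ arrays, so that the support of $g_2$ is a union of arrays. The columns are $r$--cycles generating a subgroup $T=(\zz_r)^{N/r}$. Each $g_i$ permutes the factors of $T$ and moves at least $27/28$ of them.

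Number the points so that the columns are consecutive intervals. Then $T$ and its conjugate by $x\mapsto x+1$ generate $D$. These subgroups are conjugate in $D$, so $\dim V^T\le\dim V/2$.

The normalizer of $T$ can permute the coordinates of a character of $T$ and change their signs. Thus the orbit of a nontrivial character has at least $N/r$ elements, and at least $27/56$ of them are not fixed by $g_i$. The weight spaces of the characters not fixed by $g_i$ form a free summand, of rank at least $27\dim V/(112p)$.
\end{proof}

\begin{lemma}\label{cohom}
Given $\epsilon>0$, if $n$ is sufficiently large then $\dim H_2(B;V)\le\epsilon\dim V$ for all $\ell$ and $V$.
\end{lemma}

\begin{proof}
By duality and the spectral sequence for the center of $B$, it suffices to bound $H^1$ and $H^2$ of $\alt_N$ with coefficients in a nontrivial simple module $V$. We use two results of Guralnick, Kantor, Kassabov and Lubotzky. First, for $\ell>3$ these groups have dimension $O(\dim V/\ell)$, uniformly in $N$ \cite[Section 6]{gk1}. So only finitely many primes $\ell$ remain, and we fix one. Second, the symmetric groups have presentations with a bounded number of generators and relations \cite{gk2}. The same then holds for a product of two groups of the form $\sym_a\wr\sym_b$. For such a product there is thus an absolute constant $C$ with $\dim H^j\le C\dim U$ for $j\le2$ and every module $U$.

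Take $a=\ell^{2e}$ with $e$ large. For large $n$ we have $N=ab$ with $b$ as large as we like. Let $V'$ be the $\sym_N$--module induced from $V$. The subgroup $H=\sym_a\wr\sym_b$ has index prime to $\ell$, so $H^j(\alt_N;V)$ injects into $H^j(H;V')$.

A composition factor $U$ of the $H$--module $V'$ restricts to $(\sym_a)^b$ as a sum of tensor products of simple modules, each with the same number $q$ of nontrivial factors. If $q\ge3$, the K\"unneth formula gives $H^j(H;U)=0$ for $j\le2$. If $q$ is 1 or 2, then $U$ is induced from $(\sym_a\wr\sym_q)\times(\sym_a\wr\sym_{b-q})$, which has index at least $b$. In that case $\dim H^j(H;U)\le C\dim U/b$. It remains to show that the factors with $q=0$ make up a small proportion of $V'$.

Divide each of the $b$ blocks into one spare point and $m=\ell^e-1$ rows of length $m+2$. The group $T=(\zz_{m+2}\wr\zz_m)^b$, which rotates and permutes the rows, has order prime to $\ell$. So the factors with $q=0$ have total dimension at most $\dim (V')^T$. Let $R_i\subset T$ be generated by the rotations of the $i$th rows. Let $h_i$ be the permutation that, in each block, exchanges the first point of row $i$ with the spare point and sends the second point of row $i$ to the same position in the next block, cyclically. Put $T_i=h_iTh_i^{-1}$. Then $R_i\subset T_{i'}$ for $i'\ne i$.

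The $h_i$--conjugate of the rotation of row $i$ in one block meets row $i$ of the next block in exactly one point. Therefore $\langle R_i,T_i\rangle$ contains the alternating group on the set of all spare points and $i$th rows. Conjugating by the factors of $T_i$ shows that it contains $\alt_N$. Suppose $\sum v_i=0$ with $v_i$ fixed by $T_i$. Then $v_i$ is also fixed by $R_i$, and so is 0. The fixed spaces of the $T_i$ are thus independent, and $\dim(V')^T\le\dim V'/m$. In total, $\dim H^j(\alt_N;V)\le 2C(1/b+1/m)\dim V$.
\end{proof}

\section{Building the Knots}\label{build}

In this section $u=n!$ with $n$ large, and $Y$ is the manifold of Theorem~\ref{lens}. We construct a topological cobordism from $Y$ to itself with group $B$ and Euler characteristic 0.

\subsection{A Smooth Cobordism}

Map $\pi_1(Y)$ to $B$ in two ways, sending $1\in\zz_p$ to $c_1$ and to $c_2$. The two classes in $\Omega_3^{\rm spin}(B)$ have order dividing $p$, so they are detected in $H_3(B)=H_3(\zz_p)\oplus H_3(D)$. Their first components agree, since multiplication by $j$ on $\zz_p$ acts on $H_3$ by $j^2$. Their second components vanish, since $g_i$ is conjugate to $g_i^2$. Hence there is a smooth spin cobordism $W_0$ between them, and after surgery $\pi_1(W_0)=B$. Identifying its two boundary components shows that $\sigma(W_0)$ is divisible by 16. After adding copies of a $K3$ surface with the appropriate orientation, $\sigma(W_0)=0$.

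The $p$--fold cover of $W_0$ has perfect fundamental group and is bounded by two homology spheres. So $H_2(W_0;\zz[\zz_p])$ is stably free, with a nonsingular even form. Its multisignature is 0 by (\ref{aps}), because $s(a)=s(-a)$. The multisignature is injective on the projective surgery group $L_0$ of a group of odd order \cite{ba}. Here that group equals $L_0^h(\zz[\zz_p])$, since the class number is odd. After adding copies of $S^2\times S^2$ we can therefore fix a hyperbolic basis $\mathcal E$ of $H_2(W_0;\zz[\zz_p])$. It has $2k=\chi(W_0)>0$ elements.

Let $\Pi=\pi_2(W_0)=H_2(W_0;\zz[B])$. This is a finitely generated free abelian group with an even Hermitian form over $\zz[B]$. It maps onto $H_2(W_0;\zz[\zz_p])$, since $H_2(D)=0$. By a {\it frame} we mean a sequence of $2k$ elements with the standard hyperbolic intersection matrix.

\subsection{Local Frames}

\begin{lemma}\label{real}
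There is a frame in $\Pi\otimes\rr$.
\end{lemma}

\begin{proof}
For each irreducible $V=\cc_a\otimes V_0$, the form on $H_2(W_0;V)$ must have positive and negative index at least $k\dim V$. If $V_0$ is trivial this follows from the existence of $\mathcal E$. Otherwise $H_0(W_0;V)=H_1(W_0;V)=0$, and $H_3(W_0;V)\cong H^1(W_0,\partial W_0;V)$ has dimension $m_1+m_2$. The form is nondegenerate, since $H_2(\partial W_0;V)=0$, and so its rank is $2k\dim V+m_1+m_2$.

By (\ref{aps}) and (\ref{diff}), its signature has absolute value $|\nu_1-\nu_2|\,|60-s(a)|$. If $a\ne0$ this is at most $m_1+m_2$, by Theorem~\ref{lens} and Lemma~\ref{ratio}. If $a=0$ it equals $|m_1-m_2|$.
\end{proof}

\begin{lemma}\label{local}
For every prime $\ell$, the $\ell$--adic completion of $\Pi$ contains a frame that maps to $\mathcal E$.
\end{lemma}

\begin{proof}
Let $V$ be as in Lemma~\ref{free}, of characteristic $\ell$. The Euler characteristic and duality give
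$$\dim H_2(W_0;V)\ge2k\dim V+\sum_i\dim H^0(\zz_p;V|c_i).$$
The kernel of the pairing with $H_2(W_0;V^*)$ is the image of $H_2(\partial W_0;V)\cong\bigoplus_iH^1(\zz_p;V|c_i)$. The difference $\dim H^0-\dim H^1$ for a $\zz_p$--module is at least the rank of any free summand. The spherical classes in $H_2(W_0;V)$ have codimension $\dim H_2(B;V)$. So on spherical classes the pairing has rank at least
$$2k\dim V+\frac{\dim V}{150}-\dim H_2(B;V)-\dim H_2(B;V^*).$$
By Lemmas~\ref{free} and \ref{cohom}, this is at least $2k\dim V+2$ once $n$ is large.

Write the form on a set of generators of $\Pi$ as $Q+Q^*$, and the hyperbolic matrix as $H+H^*$, with $H$ strictly triangular. Let $R$ be the $\ell$--adic group ring of $B$ and $I$ its radical. We seek a matrix $M$ over $R$ with $M^*QM\equiv H$ modulo matrices of the form $C-C^*$.

First solve this over the semisimple ring $R/I$, one factor at a time. On the factors where $D$ acts trivially, a lift of $\mathcal E$ is a solution. On a pair of factors exchanged by the involution, the rank estimate suffices. On any other factor, Morita equivalence turns $Q$ into a quadratic, Hermitian or alternating form over a finite field. Its nondegenerate part has dimension at least $2k\dim V+2$, and an anisotropic form over a finite field has dimension at most 2. So there is a hyperbolic subspace of dimension $2k\dim V$, as required.

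If $M$ is a solution up to an error $E$ with entries in $I^j$, then $M(1-(H+H^*)^{-1}E)$ is a solution up to an error in $I^{2j}$. Passing to the limit gives a frame. Its image differs from $\mathcal E$ by an isometry of the hyperbolic form over the $\ell$--adic group ring of $\zz_p$. That ring is a retract of $R$, so the frame can be corrected by the inverse isometry.
\end{proof}

\subsection{A Global Frame}

\begin{theorem}\label{frame}
There is a frame in $\Pi$.
\end{theorem}

\begin{proof}
Split $\Pi\otimes\qq=H_2(W_0;\qq[\zz_p])\oplus\Pi'$, and let $\mathcal F$ be the $\qq$--variety of frames in $\Pi'$. Let $\mathcal G$ be the simply connected cover of the special isometry group of $\Pi'$. Over $\cc$, the variety $\mathcal F$ is a product of spaces $SL_q/SL_m$, $Spin_q/Spin_m$ and $Sp_q/Sp_m$. Here $m=m_1+m_2$, which is at least 3 by Lemma~\ref{free}. Thus $\mathcal F$ is a homogeneous space of $\mathcal G$ whose stabilizer is semisimple and simply connected. Such a space satisfies the Hasse principle \cite{bo}, so Lemmas~\ref{real} and \ref{local} give a rational point.

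A simply connected semisimple group has trivial $H^1$ over each $\ell$--adic field \cite[Theorem 6.4]{pr}. With Lang's theorem at almost all primes, this shows that the finite adelic points of $\mathcal G$ act transitively on those of $\mathcal F$. Since $k>0$, the group $\mathcal G(\rr)$ has no compact factor. By strong approximation \cite[Theorem 7.12]{pr}, $\mathcal G(\qq)$ is dense in the finite adelic points of $\mathcal G$. Hence $\mathcal F(\qq)$ is dense in those of $\mathcal F$.

Consider the finite adelic points $x$ for which $(\mathcal E,x)$ lies in the completion of $\Pi$ at every prime. They form an open set, nonempty by Lemma~\ref{local}. A rational point of this set gives a frame in $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{top}]
In an oriented 4--manifold with finite fundamental group, a hyperbolic summand of $\pi_2$ is realized by a topological connected sum \cite[Chapter 10]{fq}. So $W_0\cong W\#k(S^2\times S^2)$, where $\pi_1(W)=B$ and $\chi(W)=0$. Identify the two boundary components of $W$. The result is a closed manifold $X$ with $\pi_1(X)=G$ and $\chi(X)=0$.

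Setting $t=1$ in $G$ gives the quotient of $B$ by $(2,g_1g_2^{-1})$. This is trivial, since $g_1g_2^{-1}$ is not central in $D$. Hence $X$ is a homology $S^1\times S^3$, and surgery on a loop representing $t$ yields a simply connected manifold of Euler characteristic 2. By Freedman's theorem it is $S^4$. The belt sphere of the surgery is a topological 2--knot with group $G$.
\end{proof}

\section{Infinite Cyclic Covers}\label{covers}

In this section and the next, $u$ is arbitrary and $X$ is a closed smooth 4--manifold with $\pi_1(X)=G$ and $\chi(X)=0$. We will reach a contradiction.

Let $Z$ be the infinite cyclic cover of $X$. Its group $G'$ is the amalgam of the groups $B_i=t^iBt^{-i}$ along a line, with $c_2\in B_i$ identified with $c_1\in B_{i+1}$. Killing each copy of $D$ gives a surjection $G'\to\zz_p$, whose kernel is generated by conjugates of $D$. Let $\hat Z\to Z$ be the corresponding cover. Let $\tau$ be the deck transformation given by a positive even power of $t$. It commutes with $\zz_p$, and we put $\Gamma=\langle\tau\rangle\times\zz_p$.

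Lift a connected hypersurface dual to a generator of $H^1(X)$ to $Y\subset Z$, chosen so that $\pi_1(Y)$ maps onto $\zz_p$. It divides $Z$ into halves $Z_-$ and $Z_+$, with $Y=\partial Z_-$. From now on $s$ and $P$ refer to this $Y$.

\begin{lemma}\label{homology}
The cover $\hat Z$ has the integral homology of $S^3$. The fundamental class of $\hat Z/\Gamma$ is nonzero in $H_4(\Gamma)$. The Euler characteristics $\chi(Z_\pm;\cc_a)$ are defined and independent of $a$.
\end{lemma}

\begin{proof}
We have $H_1(\hat Z)=0$ and $\chi(\hat Z/\tau)=0$, so $H_2(\hat Z)$ is a torsion module over $\zz[\tau,\tau^{-1}]$. Duality and the universal coefficient spectral sequence then give $H_2(\hat Z)=0$ and $H_3(\hat Z)=\zz$. It follows that $H^2(\Gamma;\zz_p)\cong H^2(\hat Z/\Gamma;\zz_p)$. This group is nonzero and has a nonsingular cup product form, which proves the second statement.

The preimage of $Z_\pm$ in $\hat Z$ is a finite dimensional free $\zz_p$--complex, with finitely generated homology by Mayer--Vietoris. Its chain complex is equivalent to a finite complex of projective modules, and these become free over $\cc$ by Swan's theorem \cite[Chapter IX]{br}.
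\end{proof}

Let $U$ be a connected noncompact 4--manifold with finitely many ends, each identified with an end of $Z$. Let $\xi$ be a unitary local system on $U$ that is a sum of systems $\cc_a$ on each end. Call $(U,\xi)$ a {\it standard pair}. Let $e$ be the total number of trivial summands at the ends, and write $b^j$ and $b^j_c$ for the dimensions of $H^j(U;\xi)$ and $H^j_c(U;\xi)$.

By Lemma~\ref{homology} the ends have no cohomology in degrees 1 and 2. So $H^2_c(U;\xi)\cong H^2(U;\xi)$, and the intersection form is nondegenerate. The exact sequence of the ends and the equality $b^3=b^1_c$ give
\begin{equation}\label{euler}
b^1_c=b^1-b^0+e,\qquad \rk(\xi)\,\chi(U)=b^2-2b^1_c+e .
\end{equation}
Since $H_2(Z;\cc_a)=0$, Novikov additivity shows that $\sigma(U;\xi)$ is unchanged when the ends are cut off along translates of $Y$.

\begin{theorem}\label{bound}
For $a\ne0$, $s(a)$ is odd and $|s(a)-\bar s|\le55$. Also $|\bar s|\le116$.
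\end{theorem}

\begin{proof}
Let $U_+=P\cup pZ_+$. By (\ref{euler}), $\sigma(U_+;\cc_a)\equiv\chi(U_+)+e\pmod2$. Here $e=p$ if $a=0$ and $e=0$ otherwise, so $s(a)$ is odd for $a\neq0$.

Let $V_0$ be the standard representation of $\alt_N$, of dimension $N-1$. It has $\nu_1=28u$ and $\nu_2=27u$. Extend the representation $V=\cc_a\otimes V_0$ of $B_0$ to $G'$ as follows. The $B_i$ with $i>0$ act through $\zz_p$, in the way that agrees with $V$ on $c_2$. Those with $i<0$ act through $\zz_p$, in the way that agrees with $V$ on $c_1$. This defines a local system $\xi$ on $Z$. Since $X$ is compact, the group of a small enough neighborhood of either end is conjugate into the subgroup generated by the $B_i$ with $i>0$, or by those with $i<0$. So $(Z,\xi)$ is a standard pair, with $e=m_1+m_2$.

Clearly $H_0(Z;\xi)=0$. The group $H_1(Z;\xi)$ is the kernel of the map from the sum of the coinvariants of the edge groups to the sum of those of the $B_i$. Each edge term maps isomorphically to the term of its vertex farther from $B_0$, so this kernel is 0. As $\chi(Z)=0$, equation (\ref{euler}) gives $b^2=m_1+m_2$. By (\ref{aps}) and (\ref{diff}),
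$$u\,|\bar s-s(a)|=|\sigma(Z;\xi)|\le m_1+m_2 .$$
The right side is $55u$ if $a\ne0$, and $116u-2$ if $a=0$.
\end{proof}

\section{Instantons on the Infinite Cyclic Cover}\label{inst}

A metric on $Z$ is {\it periodic} if it is invariant under some $\tau$ as above. Fix such a metric and a smooth function $f$ with $f\circ\tau=f+1$. Write $L^2_{k,\delta}$ for the Sobolev space with weight $e^{\delta|f|}$, where $\delta>0$ is small. An {\it instanton} is an anti--self--dual $SU(2)$ connection $A$ whose energy $E=\frac1{8\pi^2}\int|F_A|^2$ is finite and positive. We show that some periodic metric admits no instanton of energy $1/p$, and then that every periodic metric admits one.

The group $D$ has no nontrivial homomorphism to $SU(2)$. So $\hat Z$ carries only the trivial flat connection, and the flat connections on $Z$ are $\alpha_j=\cc_j\oplus\cc_{-j}$. Let $h_j$ be the dimension of the stabilizer of $\alpha_j$. Thus $h_0=3$, and $h_j=1$ for $j\neq0$.

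\subsection{Linear Theory}

\begin{lemma}\label{linear}
For a standard pair $(U,\xi)$ with the periodic metric on its ends, the complex
$$L^2_{4,\delta}(\xi)\xrightarrow{d}L^2_{3,\delta}(\Lambda^1\otimes\xi)\xrightarrow{d^+}L^2_{2,\delta}(\Lambda^+\otimes\xi)$$
is Fredholm, with cohomology of dimensions $0$, $b^1_c$ and $b^+$. Its index is
$$b^1_c-b^+=\tfrac12\big(e-\rk(\xi)\chi(U)-\sigma(U;\xi)\big).$$
\end{lemma}

\begin{proof}
We use Taubes's criterion \cite[Sections 3--4]{ta}. Suppose a periodic elliptic complex descends to an exact complex on $Z/\tau$ when twisted by any character $\tau\mapsto z$ with $|z|=e^{\pm\delta}$. Then it is exact on $Z$ with the weights $e^{\pm\delta f}$, and a complex modelled on it over the ends of $U$ is Fredholm.

By Lemma~\ref{homology}, the twisted de Rham complex of $\cc_a$ is exact for $z\ne1$, and has no second cohomology for any $z$. So the twisted $d^+$ is onto for $|z|=1$, and hence for $|z|$ near 1. The twisted complex $(d,d^+)$ has index 0, and is therefore exact for $z\ne1$ near the unit circle. This proves the Fredholm property. It also follows that the Laplacian on $L^2$ two--forms on $Z$ is invertible. The same is then true with the weights $e^{\pm\delta|f|}$. Cutting off on an end, we see that a harmonic 2--form in $L^2_{-\delta}(U)$ lies in $L^2_\delta$.

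Let $\omega$ be a closed form in $L^2_\delta$ of degree $j=1$ or 2, and $\beta$ a cutoff function for an end. Since $H^{j+1}_c(Z;\cc_a)=0$, a compactly supported correction makes $\beta\omega$ closed on $Z$. It is then exact in the weighted de Rham complex. So $\omega$ is the sum of a compactly supported form and the derivative of a decaying form.

A decaying 1--form with $d^+\omega=0$ is closed, by Stokes's theorem. A decaying section that is parallel on an end vanishes there. The first two cohomology groups are thus 0 and $H^1_c(U;\xi)$. The third is dual to the space of self--dual $L^2$ harmonic forms. The map from $L^2$ harmonic 2--forms to $H^2_c(U;\xi)$ preserves the wedge pairing, so it is injective. It is onto, since a compactly supported closed form and its harmonic projection pair equally with all compactly supported closed forms. The formula for the index follows from (\ref{euler}).
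\end{proof}

In particular $\hat Z$ has no nonzero $L^2$ harmonic 2--forms. It also has no connected double cover. Hence every instanton on $\hat Z$ or $Z$ has restricted holonomy group $SU(2)$.

\subsection{Decay and Compactness}

\begin{lemma}\label{decay}
There are a compact set $K\subset Z$ and constants $\epsilon,\kappa>0$ with the following property. Call an integer $i$ {\em quiet} for an instanton $A$ if its energy on $\tau^iK$ is at most $\epsilon$. Then some integer is not quiet. If all $i\ge i_0$ are quiet, there is a gauge on $\tau^{i_0}Z_+$ in which $A=\alpha_j+a$, where $a$ and each of its derivatives are $O(e^{-\kappa(f-i_0)})$. The constants are uniform in $A$ and in all metrics uniformly near the given one. The same holds on the other end, and on $\hat Z$.
\end{lemma}

\begin{proof}
Let $K_0$ be the region between $\tau^{-1}Y$ and $\tau Y$. Its group is generated by a loop $\gamma$ mapping to $1\in\zz_p$ and finitely many loops mapping to 0. In $G'$, these loops and $\gamma^p$ are products of elements of finitely many conjugates of $D$. Choose $K$ so that its interior contains $K_0$, loops for all elements of those conjugates, and disks for the relations just mentioned and for the multiplication tables.

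Suppose the energy on $K$ is $\eta^2\le\epsilon$. By Uhlenbeck's estimates, the curvature and its derivatives are $O(\eta)$ on $K_0$ and on the disks. So the holonomies satisfy the relations up to $O(\eta)$. For small $\epsilon$, the holonomy of each element of a copy of $D$ is near 1, since $D$ has no nontrivial representation. It has a bounded power within $O(\eta)$ of 1, and is therefore itself within $O(\eta)$ of 1. The holonomy on the generators of $\pi_1(K_0)$ is thus within $O(\eta)$ of that of some $\alpha_j$. Patching radial gauges over a finite cover by balls gives $A=\alpha_j+O(\eta)$ on $K_0$, with all derivatives.

Apply this to each quiet translate, with energy $\eta_i^2$. The connection $\alpha_j$ is the same for consecutive quiet $i$. The Chern--Simons invariant on $\tau^iY$, relative to $\alpha_j$, is $O(\eta_i^2)$. The energy between consecutive translates of $Y$ is the difference of these invariants; there is no integer ambiguity, since all terms are small. If all integers from $i$ on are quiet, the energy $E_i$ on $\tau^iZ_+$ therefore satisfies
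$$E_i\le C\eta_i^2\le C(E_{i-l}-E_{i+l}),$$
where $l$ depends only on $K$. This gives exponential decay of $E_i$, and hence of $\eta_i$. If all integers were quiet, letting $i\to-\infty$ would give $E=0$. Finally, consecutive gauges differ on their overlap by a parallel automorphism of $\alpha_j$, up to $O(\eta_i+\eta_{i+1})$. They can be adjusted inductively and patched.
\end{proof}

It follows that energies on $\hat Z$ are integers, and that energies on $Z$ are multiples of $1/p$.

\begin{lemma}\label{compact}
Let $A_n$ be instantons of energy $1/p$ on $Z$, for metrics converging uniformly with all derivatives to a periodic metric. After translations and gauge transformations, a subsequence converges in $L^2_{3,\delta}$. The same holds for energy 1 on $\hat Z$, unless the curvature concentrates at one point. In that case the subsequence converges to the trivial connection in $L^2_{3,\delta}$ outside every ball about the point.
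\end{lemma}

\begin{proof}
Translate so that 0 is not quiet, and take an Uhlenbeck limit on compact sets. The limit has a bubble or is not flat. Either way it carries all of the energy, and a bubble requires energy 1. So all $i$ outside a fixed interval are quiet for all large $n$. Now apply Lemma~\ref{decay}, with $\delta<\kappa$.
\end{proof}

\subsection{A Metric with No Instanton of Energy $1/p$}

\begin{lemma}\label{index}
If $A$ is an instanton of energy $1/p$ on $Z$, then the index of the weighted complex $(d_A,d_A^+)$ is less than the dimension of its first cohomology. In particular, $d_A^+$ is not onto.
\end{lemma}

\begin{proof}
Let the limits of $A$ be $\alpha_i$ on $Z_-$ and $\alpha_j$ on $Z_+$. To compute the index, deform $A$ to be flat outside a collar of $Y$. Let $U_+=P\cup pZ_+$ and $U_-=pZ_-\cup(-P)$. Inserting $p$ copies of the collar in the double of $P$ gives a connection of index $8-3\chi(P)$, while each flat connection on the double has index $-3\chi(P)$. Excision gives
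$$p\ind(A)=\ind(U_-,\ad\alpha_i)+\ind(U_+,\ad\alpha_j)+8+3\chi(P).$$
The complexification of $\ad\alpha_j$ is $\cc_0\oplus\cc_{2j}\oplus\cc_{-2j}$, and $\chi(U_-)+\chi(U_+)=2\chi(P)$. By Lemma~\ref{linear}, $\ind(A)=d+h_i+h_j$, where $d$ is the integer
$$d=\frac{8+s(2i)-s(2j)}{p}-\frac{h_i+h_j}{2}.$$

We claim that $d<0$. Integrality excludes $i=j=0$. If neither is 0, Theorem~\ref{bound} shows that $p(d+1)$ is even and at most $8+110<2p$. If just one is 0, it shows that $p(d+2)$ is odd and at most $8+171<3p$. In both cases $d\le-1$.

On the other hand, let $\phi$ be a section of the adjoint bundle that is parallel near each end for the limiting connection. Then $d_A\phi$ is a cocycle in $L^2_{3,\delta}$. Since $A$ is irreducible, it is a coboundary only if both limits of $\phi$ vanish. The first cohomology thus has dimension at least $h_i+h_j$, and the zeroth cohomology is 0.
\end{proof}

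\begin{theorem}\label{none}
Some periodic metric on $Z$ admits no instanton of energy $1/p$.
\end{theorem}

\begin{proof}
Start with a $\tau$--invariant metric. Nearby conformal structures correspond to small bundle maps $m:\Lambda^-\to\Lambda^+$, and the instanton equation becomes $F_A^+=m(F_A^-)$. By Lemma~\ref{compact}, the instantons of energy $1/p$ for $m=0$ are the translates of a compact set $\mathcal K$.

For $A\in\mathcal K$, the image of $d_A^+$ and the forms $m(F_A)$, with $m$ compactly supported, span $L^2_{2,\delta}$. Indeed, by the lemma of Freed and Uhlenbeck \cite[Section 4.3]{dk}, a self--dual form $\Phi$ with $d_A\Phi=0$ that is orthogonal to every $m(F_A)$ vanishes when the restricted holonomy of $A$ is $SU(2)$. By compactness, finitely many $m$ suffice for all of $\mathcal K$.

Replace each of these by $\sum_l(\tau^{nl})^*m$. As $n\to\infty$, the change in $m(F_A)$ tends to 0 in $L^2_{2,\delta}$, uniformly on $\mathcal K$. So the spanning property persists for some large $n$. These sums and their translates span a finite dimensional space $\mathcal V$ of $\tau^n$--invariant perturbations. It is preserved by $\tau$, and so has the spanning property at every translate of $\mathcal K$.

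By the implicit function theorem, the solutions $(A,m)$ with $m\in\mathcal V$ and $A$ in a local gauge slice form a finite dimensional manifold near each solution with $m=0$. Modulo $\tau^n$, finitely many such charts contain all solutions with $m=0$. By Lemma~\ref{compact} they contain all solutions with $m$ small. Choose a small regular value $m$ of their projections to $\mathcal V$. For the resulting periodic metric, $d_A^+$ is onto at every instanton of energy $1/p$. The index and the limits are constant in each chart, so Lemma~\ref{index} shows that there are none.
\end{proof}

\subsection{Existence of an Instanton of Energy $1/p$}

Lift a $\tau$--invariant metric to $\hat Z$, and let $\mathcal M$ be the moduli space of instantons of energy 1 there. The group $\Gamma$ acts on $\mathcal M$. We need Donaldson's collar theorem, which Taubes extended to periodic ends \cite{ta}.

\begin{lemma}\label{collar}
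The sufficiently concentrated instantons form an open subset of $\mathcal M$ on which $d_A^+$ is onto. Center and scale identify it equivariantly with $\hat Z\times(0,\lambda_0)$.
\end{lemma}

\begin{proof}
The hypotheses in \cite{ta} are imposed on a fundamental segment, while ours concern all of $\hat Z$, so we check what the argument requires. As $\Gamma$ acts cocompactly, it suffices to work near one bubble point. Apart from estimates in a ball about that point, the gluing theorem \cite[Sections 7.2 and 8.2]{dk} uses three facts about the background connection, here the trivial one.

First, $d^+$ must have a bounded right inverse. This follows from Lemma~\ref{linear}, applied to $(Z,\bigoplus_a\cc_a)$. Second, the background must have no infinitesimal deformations modulo gauge. By the same lemma its first cohomology is $H^1_c(\hat Z)\otimes\mathfrak{su}(2)\cong\mathfrak{su}(2)$, which is accounted for by gauge transformations with different limits on the two ends. Third, a concentrated instanton must be close to the background outside the ball, in the norm being used. This is Lemma~\ref{compact}.

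The gluing parameter in $SO(3)$ is cancelled by the stabilizer of the background, leaving the center and scale. These are defined from the curvature density, so they are equivariant.
\end{proof}

\begin{theorem}\label{exists}
Every periodic metric on $Z$ admits an instanton of energy $1/p$.
\end{theorem}

\begin{proof}
Suppose first that $\zz_p$ fixes a point $[A]\in\mathcal M$. A generator lifts to a bundle map preserving $A$, whose $p$th power is $\pm1$. As $p$ is odd, one of the two lifts has order $p$, and $A$ descends to the required instanton.

Otherwise $\Gamma$ acts freely on $\mathcal M$, since an element of infinite order cannot preserve a nonzero integrable curvature density. Let $\mathcal B$ be the Hilbert manifold of irreducible connections of charge one that are trivial at infinity up to $L^2_{3,\delta}$, modulo gauge transformations that are constant at each end up to $L^2_{4,\delta}$. Then $\mathcal M$ is the zero set of the Fredholm section $F^+$ over $\mathcal B$. By Lemma~\ref{linear} and excision the weighted complex has index $3+8$. The limits of gauge transformations account for 6, so the section has index 5.

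Its determinant line is trivial. To see this, represent a loop in $\mathcal B$ by connections that are trivial outside a compact set, and transfer it by excision to a closed 4--manifold. There the determinant line of an $SU(2)$ bundle is trivial \cite{do}.

The action of $\Gamma$ is proper and free near $\mathcal M$. By Lemma~\ref{compact}, the quotient $\mathcal M/\Gamma$ is compact outside the collar. Perturb the section on the quotient, away from a smaller collar, to make it transverse. Then cut off the end of the collar. Upstairs this gives an orientable 5--manifold with boundary $\hat Z$, on which $\Gamma$ acts freely, properly and cocompactly. On the component containing $\hat Z$ the action preserves orientation, since it does so on the boundary. The quotient of that component shows that the class of $\hat Z/\Gamma$ vanishes in $H_4(\Gamma)$, contrary to Lemma~\ref{homology}.
\end{proof}

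Theorems~\ref{none} and \ref{exists} contradict each other. So $X$ does not exist, and Theorem~\ref{smooth} is proved.

\section{Open problems}\label{open}

Is there a group that is the fundamental group of a topological homology 4--sphere but of no smooth one? Surgery on a generator of $H_1$ turns our examples into homology spheres, but it raises the Euler characteristic to 2. Every nontrivial finite cover then has $b^+>0$, and the argument of Section~\ref{inst} no longer applies.

Livingston \cite{li} also conjectured that the groups of homology 4--spheres are exactly those of complements of compact contractible submanifolds of $S^4$. One inclusion fails, in either category. Let $\pi$ be the group of an aspherical homology 4--sphere \cite{rt}, so that its $L^2$ Betti numbers satisfy $\beta_2(\pi)-2\beta_1(\pi)=2$. Suppose it is the group of such a complement, with closure $W$. The image of $\pi_1(\partial W)$ normally generates $\pi$, so it is nontrivial, and $\beta_0(\partial W)\le1/2$ in the induced cover. Duality gives $\beta_3(W)\le\beta_1(\pi)+1/2$. Hence $1=\chi(W)\ge\beta_2(\pi)-2\beta_1(\pi)-1/2=3/2$, which is absurd. We have not decided the other inclusion.

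Finally, the groups $G_u$ are very large, and their torsion is essential to the construction. Is every torsion free topological 2--knot group the group of a smooth 2--knot?

\end{document}
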